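# A short proof of shock formation for the two-dimensional compressible Euler equations with vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Luk and Speck proved that shock formation in simple plane waves of the 2D barotropic Euler equations is stable under perturbations that break the symmetry and carry vorticity. We prove their theorem by one weighted energy estimate for the first-order equations. The argument applies to a simple fastest family of a symmetric hyperbolic system, allows large amplitude, and assumes nothing about the shape of the first singularity.

## 1. Introduction

**Known results.** Alinhac [Al99] proved shock formation for quasilinear wave equations under a non-degeneracy condition, using Nash–Moser iteration. Christodoulou [Ch] removed that condition for irrotational fluids; see also [CM]. Speck, Holzegel, Luk and Wong [SHLW] adapted his method to nearly plane waves. Luk and Speck included vorticity in two dimensions [LS18], and vorticity and entropy in three [LS24].

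The 169-page proof in [LS18] rewrites the equations as a wave–transport system. It needs an extra derivative of the vorticity, two renormalizations of the curvature of the sound fronts, and a hierarchy of singular energies with carefully tracked constants. The same framework underlies the recent works [AS, KWYY]. Speck [Sp18, Sp19] treated certain other systems with several speeds.

Two other methods are known: the self-similar analysis of Buckmaster, Shkoller and Vicol [BSV], and the energy method of Shkoller and Vicol [SV], which gives uniform $H^7$ bounds and goes past the first singular time. Both assume a non-degenerate first singularity, so neither implies the theorem of [LS18].

**What is new.** Theorem 1 is a shock formation theorem for symmetric hyperbolic systems. Its proof occupies Sections 3–5 and has three steps.

1. Differentiate the first-order system in coordinates that flatten the fastest fronts. Alinhac's good unknown then satisfies an equation with no loss of derivatives and no singular coefficient.
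2. Apply the ordinary energy estimate with the weight $\tau^2e^{-K(t+u)}$, where $\tau$ is essentially the remaining time.
3. Recover all lower derivatives by integrating in time.

No wave equation, renormalized curvature or extra regularity of the vorticity is used to reach the shock. Section 6 deduces the Luk–Speck theorem from its original hypotheses, including its top-order estimates, with better rates. The only results quoted are Sobolev and Moser inequalities and the classical local theory of symmetric hyperbolic systems [Ma, Ch. 2]: local existence, uniqueness and finite speed of propagation for smooth data.

**Borrowed ideas.** The good unknown is from [Al89]. Graph coordinates for the fronts, and weights that vanish at the singularity, appear in [Al99] and [SV]. The use of fluxes through the fronts and of the linear vanishing of the Jacobian is from [Ch]. The division into small and large derivatives is from [SHLW]. Lemma 8 uses the renormalization idea of [KR, Ch].

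## 2. A theorem for symmetric hyperbolic systems

Consider
$$\partial_0U+A(U)\partial_1U+B(U)\partial_2U=0,\qquad (x^1,x^2)\in\mathbb R\times\mathbb T,\quad U\in\mathbb R^m, \tag{1}$$
with $A,B$ smooth and symmetric. Fix a compact set $\mathcal K$ of states. For $(U,p)$ near $\mathcal K\times\{0\}$, assume that the largest eigenvalue $\lambda(U,p)$ of $A-pB$ is simple, with a smooth unit eigenvector $r$, and that
$$\Lambda:=\lambda-A+pB=E^TE$$
for a smooth $(m-1)\times m$ matrix $E(U,p)$. Then $E$ has kernel $\mathbb Rr$ and a smooth right inverse $E^+$.

We use coordinates $(t,u,y)$ defined by $x^0=t$, $x^1=\phi(t,u,y)$, $x^2=y$, where
$$\phi_t=\lambda(U,\phi_y),\qquad \phi(0,u,y)=1-u. \tag{2}$$
Subscripts $t,u,y$ denote total derivatives in these coordinates. Subscripts $U,p$ denote partial derivatives of functions of $(U,p)$. Put
$$p=\phi_y,\qquad J=-\phi_u,\qquad L=\partial_t-\lambda_p\partial_y .$$
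Then $\partial_u=-J\partial_1$, $\partial_y=\partial_2+p\partial_1$ and $\partial_t=\partial_0+\lambda\partial_1$. The integral curves of $L$ are called *rays*.

Fix $T_1>0$ and $u_0\in(0,1]$. Write
$$\Sigma_t=\{t\}\times[0,u_0]\times\mathbb T,\qquad P_u^t=[0,t]\times\{u\}\times\mathbb T,\qquad P_0=P_0^{T_1},$$
and let $\Sigma_0^1$ be $\Sigma_0$ for $u_0=1$. As in [LS18], the solution on and just ahead of the front $P_0$ is regarded as given; it depends only on the data in $x^1\ge1$. It and the initial data are assumed smooth, but no constant will depend on norms other than those listed.

A *derivative* means $\partial^\beta U$ or $\partial^\beta\phi$, where $\beta=(\beta_t,\beta_u,\beta_y)\neq0$ and **$\beta_u\le2$**. Its *order* is $|\beta|$ and its *$u$-order* is $\beta_u$. The *large* derivatives are
$$U_u,\quad U_{uu},\quad \phi_t,\quad \phi_{tu},\quad \phi_{tuu},\quad \phi_u,\quad \phi_{uu}.$$
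All others, including $p$, are *small*. They vanish for a simple plane wave $U=U(u)$, $\phi=1-u+t\lambda(U(u),0)$.

Fix integers with $N/2<\ell\le N-5$, for example $N=11$, $\ell=6$. The hypotheses are:

* **(H1)** On $\Sigma_0^1$ we have $U\in\mathcal K$ and $|\partial_u^jU|\le M$ for $1\le j\le3$. There the small derivatives of order $\le N$ have $L^2$ norm $\le\epsilon$, and those of order $\le\ell$ have sup norm $\le\epsilon$.
* **(H2)** On $P_0$ the small derivatives of order $\le N$ and $u$-order $\le1$ have $L^2$ norm $\le\epsilon$.

Let $T_*$ be the supremum of the times $T$ such that $(U,\phi)$ is smooth, with $J>0$, on $[0,T]\times[0,u_0]\times\mathbb T$. Put
$$J_\star(t)=\min\{1,\min_{\Sigma_t}J\},\qquad \kappa(u,y)=\lambda_UU_u|_{t=0},\qquad \kappa_*=\max_{\Sigma_0}\kappa .$$
Implicit constants depend only on the system, $\mathcal K$, $M$, $T_1$ and $N$.

**Theorem 1.** *Assume (H1) and (H2) with $\epsilon>0$ sufficiently small. For $t<T_*$, $t\le T_1$, the following hold.*

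*(a) The small derivatives of order $\le\ell$ are $O(\epsilon)$, as are those of order $\le N-4$ and $u$-order $\le1$. The large derivatives, $U_{uuu}$, $J_{uu}$ and $LJ_{uu}$ are $O(1)$, and $LU_{uuu}=O(\epsilon)$.*

*(b) A small derivative of order $k$ has $L^2(\Sigma_t)$ norm $O(\epsilon)$ if $k\le N-2$, $O(\epsilon J_\star^{-1/2})$ if $k=N-1$, and $O(\epsilon J_\star^{-3/2})$ if $k=N$.*

*(c) $J=1-t\kappa+O(\epsilon)$, $\ LJ=-\kappa+O(\epsilon)$, $\ E\partial_1U=O(\epsilon)$ and $|\nabla U|\lesssim1/J$.*

*(d) Either $T_*>T_1$, or $U$ and $J$ extend continuously to $\Sigma_{T_*}$ and $J$ has a zero there. Near each such zero,*
$$-\lambda_U\partial_1U=\big(T_*^{-1}+O(\epsilon)\big)/J .$$
*If $\kappa_*T_1\ge3/2$, the second case occurs and $T_*=(1+O(\epsilon))/\kappa_*$.*

## 3. The differentiated equations

Put $\mathcal T=\partial_t+B\partial_y=L+\Lambda_p\partial_y$ and $\zeta=E\partial_1U$. Equation (1) reads $\mathcal TU=\Lambda\partial_1U$, so
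$$\mathcal TU=E^T\zeta, \tag{3a}$$
$$EU_u=\phi_u\zeta. \tag{3b}$$
We always use (3a) to regard $\zeta=(E^+)^T\mathcal TU$ as a linear function of $U_t,U_y$, with coefficients smooth in $(U,p)$.

Fix $0<T<T_*$ with $T\le T_1$, and put $\eta=\sqrt\epsilon$. We make one bootstrap assumption on $[0,T]\times[0,u_0]\times\mathbb T$:
$$\text{every small derivative of order}\le\ell\text{ has absolute value}\le\eta. \tag{B}$$
Integration in $t$ shows that $(U,p)$ stays $O(\eta)$-close to $\mathcal K\times\{0\}$ and that the large derivatives are $O(1)$.

**Products.** The *weight* of a product $f(U,p)D_1\cdots D_j$, with $f$ smooth and $D_i$ components of derivatives, is $\sum_i(\operatorname{order}D_i-1)$. A *term* is such a product with weight $<2\ell$ and at least one small factor. At most one factor of a term has order $>\ell$. Hence **a term is bounded by a constant times one of its small factors**. This is the only product estimate we need.

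The Leibniz remainders in Sections 3–5 have weight $\le N<2\ell$. They have a small factor because they contain $\zeta$, or a $t$- or $y$-derivative of $U$ or $p$, possibly differentiated further.

Let $S$ be the sum of the absolute values of all small derivatives of order $\le N$. Let $s$ be the same sum without the derivatives of $U$ of order $N$.

**Equations along rays.** Differentiating (2) gives
$$L\partial^\beta\phi=\lambda_U\partial^\beta U+\mathcal R_\beta, \tag{4}$$
where the factors in $\mathcal R_\beta$ are $\partial^\gamma U$ and $\partial^\gamma p$ with $0<\gamma<\beta$. Thus $L$ does not raise the order of a derivative of $\phi$. In particular,
$$LJ=-\lambda_UU_u,\qquad Lp=\lambda_UU_y,$$
and $|Lf|\lesssim S$ for every derivative $f$ counted in $s$.

Put $h=E_pr$, so that $\Lambda_pr=E^Th$. Differentiate (3a) in $u$, take the scalar product with $r$, and insert $EU_{uy}=p_u\zeta-J\zeta_y-E_yU_u$ from (3b). The two products containing $p_u$ cancel, leaving
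$$r\cdot LU_u=h\cdot(J\zeta_y+E_yU_u)+\zeta\cdot(E_UU_u)r-r\cdot(B_UU_u)U_y. \tag{5}$$
Applying $L$ to (3b) gives $E\,LU_u=(\lambda_UU_u)\zeta-JL\zeta-(LE)U_u$. Therefore
$$LU_u=M_1U_u+JM_2, \tag{6}$$
where the entries of $M_1,M_2$ are sums of terms whose factors have order $\le2$ and $u$-order $0$.

**The top order.** Fix $\alpha$ with $|\alpha|=N$, $\alpha_u\le2$, and write $\dot f=\partial^\alpha f$. Define
$$Z=\begin{cases}E\dot U-\zeta\dot\phi,&\alpha_u\le1,\\[2pt] \partial^\beta(EU_{uu}-\zeta\phi_{uu})=-\partial^\beta(E_uU_u-\zeta_u\phi_u),&\partial^\alpha=\partial^\beta\partial_u^2.\end{cases} \tag{7}$$
The equality in the second line follows from (3b). This choice will prevent third $u$-derivatives from appearing. In both cases
$$Z=E\dot U-\zeta\dot\phi+R,$$
where $R$ is a sum of terms with factors of order $\le N-1$. The good unknown is
$$V=\dot U+\psi U_u+E^+R,\qquad \psi=\dot\phi/J .$$
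By (3b), $EV=Z$.

**Lemma 2.** *Under (B),*
$$\mathcal T(JV)+E^TZ_u=J\,O(S)+E^TO(S)+O(|Z|+s+\eta S), \tag{8}$$
$$JL\psi=\lambda_UV+O(s). \tag{9}$$

*Proof.* Apply $\partial^\alpha$ to (3a), (3b) and (2). Since $\dot E=E_p\dot p+O(S)$,
$$\mathcal T\dot U=E^T\dot\zeta+E_p^T\zeta\,\dot p+O(S),$$
$$Z_u+E_pU_u\,\dot p+J\dot\zeta=O(S),$$
$$L\dot\phi=\lambda_U\dot U+O(s).$$
When $\alpha_u=2$, the middle identity is obtained by applying $\partial^\beta$ to
$$0=\partial_u(EU_{uu}-\zeta\phi_{uu})+(E_{uu}U_u-\zeta_{uu}\phi_u)+(E_uU_{uu}-\zeta_u\phi_{uu}).$$
So the remainders have $u$-order $\le2$ in every case.

Multiply the first identity by $J$, multiply the second by $E^T$, and add. Then $\dot\zeta$ cancels. Using $-J\zeta=EU_u$ and $\Lambda_p=E^TE_p+E_p^TE$, we obtain
$$J\mathcal T\dot U+\Lambda_pU_u\,\dot p+E^TZ_u=J\,O(S)+E^TO(S).$$
Now $JV=J\dot U+\dot\phi U_u+JE^+R$. Since $\mathcal T=L+\Lambda_p\partial_y$ and $|J_y|\le\eta$,
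$$\mathcal T(JV)=J\mathcal T\dot U+\Lambda_pU_u\,\dot p+(LJ)\dot U+(L\dot\phi)U_u+J\,O(S)+O(s+\eta S).$$
It remains to bound
$$(LJ)\dot U+(L\dot\phi)U_u=(\lambda_U\dot U)U_u-(\lambda_UU_u)\dot U+O(s).$$
The bilinear expression on the right vanishes when $\dot U$ and $U_u$ are both parallel to $r$. It is therefore
$$O(|E\dot U|+|EU_u||\dot U|)=O(|Z|+s+\eta S).$$
This proves (8). Finally, $JL\psi=L\dot\phi-\psi LJ=\lambda_U(\dot U+\psi U_u)+O(s)$, which is (9). ∎

## 4. The energy estimate

By (B), $|J_{tt}|\le\eta$ and $|J_t|\le C_0$ for a constant $C_0\ge1$. Define
$$\tau(t)=T-t+J_\star(T)/C_0 .$$

**Lemma 3.** *On $[0,T]$ we have $\tau\approx J_\star$, and $2J/\tau+J_t\ge c_0$ for a constant $c_0>0$.*

*Proof.* Since $J=1$ initially, comparison with the chord gives, for small $\eta$,
$$J(t)\ge\frac{T-t}{T}+\frac tTJ_\star(T)-\eta t(T-t)\ge\frac{T-t}{2T}+\frac tTJ_\star(T).$$
The right side is at least $(T-t)/(2T_1)$ and at least $J_\star(T)/2$. Hence $J_\star\gtrsim\tau$. The bound on $J_t$ gives $J_\star\le C_0\tau$.

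By Taylor's formula,
$$J+\tau J_t\ge J(T)-\eta(T-t)^2-J_\star(T)\ge-\eta\tau^2 .$$
Thus $2J/\tau+J_t\ge J/\tau-\eta\tau\ge c_0$. ∎

**Proposition 4.** *Under (B), for $t\le T$, $u\le u_0$ and every $\alpha$ as above,*
$$\|S\|_{L^2(\Sigma_t)}\lesssim\epsilon\,\tau^{-3/2},\qquad \|\tau Z\|_{L^2(P_u^T)}\lesssim\epsilon .$$

*Proof.* For $K\ge1$ put
$$w=\tau^2e^{-K(t+u)},\qquad |f|_t^2=\int_{\Sigma_t}w|f|^2,\qquad \|f\|^2=\int_0^T|f|_t^2\,dt .$$
Until $K$ is chosen, constants do not depend on it.

The divergence of $L$ is $-(\lambda_p)_y=O(\eta)$. Integrating $L(w|f|^2)$ and $L(\tau w|f|^2)$ and using Young's inequality therefore gives
$$\sup_t|f|_t^2+K\|f\|^2\lesssim|f|_0^2+K^{-1}\|Lf\|^2,$$
$$\sup_t\tau|f|_t^2+\|f\|^2\lesssim|f|_0^2+\|\tau Lf\|^2 .$$
Apply the first inequality to the derivatives counted in $s$. Apply the second to $\psi$, using (9) and $\tau\lesssim J$. By (H1),
$$\sup_t|s|_t\lesssim\epsilon+\|S\|,\qquad \|s\|\lesssim\epsilon+K^{-1}\|S\|, \tag{10}$$
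$$\sup_t\tau^{1/2}|\psi|_t+\|\psi\|\lesssim\epsilon+\|V\|+\|s\|. \tag{11}$$

Take the scalar product of (8) with $2V$. Since $B$ is symmetric, $EV=Z$, and $J_y,B_y=O(\eta)$,
$$\partial_t(J|V|^2)+\partial_y(JV\cdot BV)+\partial_u|Z|^2+J_t|V|^2\le C\big(J|V|S+|Z|S+|V|(|Z|+s+\eta S+\eta|V|)\big).$$
Multiply by $w$ and integrate over $[0,t]\times[0,u]\times\mathbb T$. The bulk integrand on the left is $w$ times
$$(2J/\tau+J_t+KJ)|V|^2+K|Z|^2\ \ge\ (c_0+KJ)|V|^2+K|Z|^2 .$$
For $K$ large and $\eta$ small, Young's inequality bounds the right side by half of this lower bound, plus $C(K^{-1}+\eta^2)S^2+Cs^2$.

The integral over $t=0$ is $O(\epsilon^2)$ by (H1). The integral over $u=0$ is $O(\epsilon^2)$ by (H2), because (7) expresses $Z$ through factors of $u$-order $\le1$. Using (10), we get
$$\sup_t|J^{1/2}V|_t+\sup_u\|w^{1/2}Z\|_{L^2(P_u^T)}+\|V\|\lesssim\epsilon+(K^{-1/2}+\eta)\|S\|. \tag{12}$$

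The definition of $V$ gives $S\lesssim s+\sum_\alpha(|V|+|\psi|)$. So (10)–(12) imply
$$\|S\|\lesssim\epsilon+(K^{-1/2}+\eta)\|S\| .$$
Fix $K$ large and take $\epsilon$ small. Then $\|S\|\lesssim\epsilon$, and the left sides of (10)–(12) are $O(\epsilon)$. Since now $w\approx\tau^2$ and $J\gtrsim\tau$, the proposition follows. ∎

## 5. Proof of Theorem 1

**Lower orders.** If $f$ is a small derivative, so is $f_t$. Integrating the bound $\epsilon\tau^{-3/2}$ once in time gives $\epsilon\tau^{-1/2}$, and further integrations give $\epsilon$. This is (b), under assumption (B).

**Sup norms.** Let $f$ be small, of order $\le N-4$ and $u$-order $\le1$. Integration from $u=0$ and Sobolev embedding give
$$|f|\lesssim\|f\|_{H^2(P_0)}+\|f_u\|_{L^2(\Sigma_t)}+\|f_{uy}\|_{L^2(\Sigma_t)}\lesssim\epsilon,$$
uniformly in $u_0$.

Let $m_2(t)$ be the supremum on $\Sigma_t$ of the small derivatives of order $\le\ell$ and $u$-order $2$. For such a derivative $f$, compute $Lf$ from (4) or by differentiating (6). The result is a sum of terms. Their factors of $u$-order $2$ have order $\le\ell$, and their other factors have order $\le\ell+1\le N-4$. Thus $|Lf|\lesssim\epsilon+m_2$, and Gronwall's inequality gives $m_2\lesssim\epsilon$.

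This improves (B). By continuity, (B) and its consequences hold for all $T<T_*$ with $T\le T_1$.

Applying $\partial_u^2$ to (6) and to $LJ=-\lambda_UU_u$ gives the linear system
$$LU_{uuu}=O(\epsilon)(1+|U_{uuu}|+|J_{uu}|),\qquad LJ_{uu}=-\lambda_UU_{uuu}+O(1).$$
Integrating it completes (a). Part (c) follows because $J_t|_{t=0}=-\kappa$ and $J_{tt},J_y,\zeta=O(\epsilon)$.

**Continuation.** Label each ray by its initial point $(u,\vartheta)$. Then $L\log(\partial y/\partial\vartheta)=-(\lambda_p)_y=O(\epsilon)$. Also $\phi$ is monotone in $u$. Hence $(t,u,\vartheta)\mapsto(t,x^1,x^2)$ is a diffeomorphism while $J>0$, with Jacobian of size comparable to $J$.

Suppose $T_*\le T_1$. By (a), $U$ and $J$ extend continuously to $\Sigma_{T_*}$. Suppose also that $J$ has no zero there. Then $\nabla U$ is bounded, and the Cartesian slices
$$\{\phi(t,u_0,x^2)\le x^1\le\phi(t,0,x^2)\}$$
are uniformly Lipschitz domains. The usual Cartesian $H^k$ energy estimate applies on them for every $k$. Its commutators are controlled by Moser's inequality. Its boundary term at $u=u_0$ has a good sign because $\Lambda\ge0$, and its boundary term on $P_0$ is finite.

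So $U$ is smooth up to $T_*$. By local existence and finite speed of propagation it extends beyond $T_*$. The method of characteristics extends $\phi$ as well, since the Jacobian above is nonzero. This contradicts the definition of $T_*$.

Thus $0=\min_{\Sigma_{T_*}}J=1-T_*\kappa_*+O(\epsilon)$. Near a zero of $J$, (c) gives
$$-J\lambda_U\partial_1U=-LJ=T_*^{-1}+O(\epsilon).$$
If $\kappa_*T_1\ge3/2$, then (c) excludes $T_*>T_1$. This proves (d). ∎

## 6. The theorem of Luk and Speck

### 6.1 Notation and statement

Let $\varrho$ be the logarithmic density and $c=c_s(\varrho)>0$ the sound speed, with $c_s(0)=1$. Put
$$\Psi=(\varrho,v^1,v^2),\qquad \varpi=e^{-\varrho}\operatorname{curl}v,\qquad \sigma=\int_0^\varrho c_s,\qquad c'=\frac{dc}{d\sigma}=\frac{c_s'}{c_s}.$$
With $D=\partial_0+v\cdot\nabla$, the Euler equations give
$$D\sigma+c\operatorname{div}v=0,\qquad Dv+c\nabla\sigma=0,\qquad D\varpi=0 .$$
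This is a system (1) for $U=(\sigma,v,\varpi)$. With $g=\sqrt{1+p^2}$, $\mathbf n=(1,-p)/g$ and $\mathbf e=(p,1)/g$,
$$\lambda=v^1-pv^2+cg,\qquad r=\frac{(1,\mathbf n,0)}{\sqrt2},$$
$$E(\xi_0,\xi,\xi_3)=\sqrt{cg}\,(\xi_0-\mathbf n\cdot\xi,\ \mathbf e\cdot\xi,\ \xi_3),\qquad h=\sqrt{\frac{c}{2g^3}}\,(0,1,0).$$

Our $u,\vartheta,L$ are those of [LS18]. Their other objects are
$$\mu=\frac J{cg},\qquad L^i=v^i+c\,\mathbf n^i,\qquad X=-c\,\mathbf n\cdot\nabla,\qquad Y=g^{-2}\partial_y,$$
$$\breve X=\mu X=\partial_u+g^{-2}pJ\partial_y,\qquad \operatorname{tr}\chi=L\log(g/c)-(\lambda_p)_y .$$
Their quantity $\frac12\vec G_{LL}\diamond\breve X\Psi$ is $\Gamma=-\lambda_U\breve XU/(cg)$. Put $\mu_\star=\min\{1,\min_{\Sigma_t}\mu\}\approx J_\star$.

Let $\mathcal Z^{k;j}$ denote any word of length $\le k$ in $L,Y,\breve X$ with at most $j$ letters $\breve X$, and let $\mathcal P^k=\mathcal Z^{k;0}$. A subscript $*$ means that the word contains $L$ or $Y$. A subscript $**$ means that it contains $Y$ or two letters $L$. Set
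$$\delta_*=\sup_{\Sigma_0^1}\,[c^{-1}(1+c_s')\breve Xv^1]_+>0,\qquad T_1=2/\delta_* .$$
We need only the following part of the hypotheses of [LS18]. Constants may depend on $\delta$, $\delta_*$ and the equation of state.

* **(E1)** On $\Sigma_0^1$, $|\Psi|\le a$ and $|\breve X^j\Psi|\le\delta$ for $1\le j\le3$. The quantities $\mathcal Z_*^{21;2}(\Psi,L^i)$, $\mathcal Z_{**}^{21;1}\mu$, $\mathcal P^{21}\varpi$ are $O(\epsilon)$ in $L^2$. The quantities $\mathcal Z_*^{12;2}\Psi$, $\mathcal Z_*^{11;2}L^i$, $\mathcal Z_{**}^{11;1}\mu$, $\mathcal P^{12}\varpi$ are $O(\epsilon)$ in $L^\infty$.
* **(E2)** On $P_0$, $\mathcal Z^{21;1}\Psi$ and $\mathcal P^{21}\varpi$ are $O(\epsilon)$ in $L^2$, while $\mathcal Z^{19;1}\Psi$, $\mathcal P^{19}\varpi$ and $\mu-1$ are $O(\epsilon)$ in $L^\infty$.

The October 2016 version of [LS18] takes $a=\epsilon$. Interpolation then prevents $\epsilon\to0$ with $\delta,\delta_*$ fixed. We therefore allow a separate amplitude $a\ge\epsilon$, as in [LS24].

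**Theorem 5 (Luk–Speck).** *Assume $1+c_s'(0)\ne0$, (E1) and (E2). Let $a$ be small in terms of the equation of state, and let $\epsilon\le a$ be small in terms of $\delta,\delta_*$. The following hold uniformly in $u_0$, for $t<T_*$, $t\le2/\delta_*$.*

***(i) Lifespan.** The map $(t,u,\vartheta)\mapsto(t,x)$ is a diffeomorphism. Either $T_*>2/\delta_*$, or $T_*$ is the classical lifespan and is the first time at which $\mu_\star$ reaches $0$. For $u_0=1$ the second case occurs, and $T_*=(1+O(a))/\delta_*$.*

***(ii) Pointwise bounds.** The quantities*
$$\mathcal Z_*^{13;1}\Psi,\quad \mathcal Z_*^{12;2}\Psi,\quad L\breve X^3\Psi,\quad \mathcal Z_*^{11;2}L^i,\quad \mathcal Z_{**}^{11;1}\mu,$$
$$\mathcal Z^{11;1}\operatorname{tr}\chi,\quad \mathcal Z^{10;2}\operatorname{tr}\chi,\quad \mathcal P^{13}\varpi,\quad \mathcal Z^{12;2}\varpi$$
*and the Cartesian gradient of $\varpi$ are $O(\epsilon)$. For $j\le2$,*
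$$L\breve X^j\mu=\breve X^j\Gamma+O(\epsilon),\qquad L\breve X^j\Gamma=O(\epsilon).$$

***(iii) $L^2$ bounds.** Consider*
$$\mathcal Z_*^{k;2}\Psi,\quad \mathcal P^k\varpi,\quad \mathcal Z_*^{k-1;2}L^i,\quad \mathcal Z_{**}^{k-1;1}\mu,\quad \mathcal Z^{k-2;2}\operatorname{tr}\chi,$$
*together with $L$ applied to the last three. Their $L^2(\Sigma_t)$ norms are $O(\epsilon)$ for $k\le19$ and $O(\epsilon\mu_\star^{-3/2})$ for $k\le21$. The latter bound also holds for $\mu Y^{20}\operatorname{tr}\chi$ and $\mu Y^{19}\breve X\operatorname{tr}\chi$.*

*The $L^2(P_u^t)$ norms of $\mathcal Z_*^{k;1}\Psi$ and $\mathcal P^k\varpi$ are $O(\epsilon)$ for $k\le18$ and $O(\epsilon\mu_\star^{-3})$ for $k\le21$.*

***(iv) The singularity.** If $T_*\le2/\delta_*$, then $\mathcal Z^{11;2}\Psi$, $\breve X^3\Psi$, $\mathcal Z^{10;2}L^i$, $\mathcal Z^{11;1}\mu$ and $\breve X^2\mu$ extend to $\Sigma_{T_*}$ as bounded functions of $(t,u,\vartheta)$. In a past neighborhood of each zero of $\mu$,*
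$$|X\varrho|,\ |Xv^1|\ \ge\ \frac{\delta_*}{8|1+c_s'(0)|}\,\frac1\mu .$$
*At all other points of $\Sigma_{T_*}$ these derivatives are finite.*

**Comparison with the original statement.** The energies $\mathbb Q_{k-1},\mathbb K_{k-1},\mathbb V_k$ of [LS18] are bounded by the squares of the norms in (iii). Every rate stated there for $k\ge19$ is $\mu_\star^{-3.4}$ or worse, so (iii), with $u_0=u$, implies all their $L^2$ bounds. Their low-order bound for $\mu$ is printed with $\mathcal Z_*$ and must be read with $\mathcal Z_{**}$, since $L\mu$ is not small.

Their remaining sup bounds follow by integrating (ii) along rays. The quantities $\breve X^j\Psi$ ($j\le3$) and $\breve X^j(L^i,\Gamma)$ ($j\le2$) change at rate $O(\epsilon)$, and $\breve X^j\mu$ ($j\le2$) is affine in $t$ up to $O(\epsilon)$. In particular $\Psi=O(a)$, so the acoustical metric is $O(a)$-close to the Minkowski metric and $X$ has Euclidean length $1+O(a)$. Their pointwise "transport inequalities" are the Leibniz rule for the equations for $LJ$ and $Lp$, under the bounds (ii).

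### 6.2 Changing frames and checking the hypotheses

From now on $N=21$ and $\ell=12$. All products below have weight $\le22<2\ell$.

A *frame derivative* of order $k$ is a word of length $k$ applied to $U$, or of length $k-1$ applied to $p$ or $J$. Its $u$-order is the number of letters $\breve X$, plus one in the case of $J$, and is required to be $\le2$. The small ones are $\mathcal Z_*U$, $\mathcal Zp$ and $\mathcal Z_{**}J$.

**Lemma 6.** *A small frame derivative of order $k$ and $u$-order $j$ is a sum of terms of weight $\le k-1$ with factors of $u$-order $\le j$. The same holds with frame and coordinate derivatives exchanged.*

*Proof.* The fields $L,\breve X,Y$ equal $\partial_t,\partial_u,0$ plus multiples of $\partial_y$. Expand the word. Any product that uses such a multiple has a factor differentiated in $y$, which is small. What remains, if anything, is the corresponding coordinate derivative. The coefficient $J$ in $\breve X$ has the same $u$-order as $\partial_u$.

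For the converse, argue in the same way with (2) and
$$\partial_t=L+\lambda_pg^2Y,\qquad \partial_u=\breve X-pJY,\qquad \partial_y=g^2Y. \qquad ∎$$

By the chain rule, the five quantities displayed in (iii) are also sums of terms with factors of order $\le k$. In the last three, and in frame derivatives of $p$ and $J$, the $U$-factors have order $\le k-1$. By (4), applying $L$ to these quantities still produces only factors of order $\le k$.

We check (H1) and (H2), first ignoring $\varpi$, which does not enter $\lambda$.

On $\Sigma_0^1$ we have $p=0$ and $J=1$. The functions $\sigma$, $p$, $J/\mu$ are smooth in $(\Psi,L^i)$. So (E1) gives the bounds of (H1) for frame derivatives, with one extra order in $L^2$ for $p$ and $J$. The frame derivatives that are not small are bounded, by (E1) and $LJ=-\lambda_UU_u$. Lemma 6 gives (H1), with $C\epsilon$ in place of $\epsilon$.

On $P_0$, let $F_k$ be the sum of $|f|$ over the small frame derivatives $f$ of $p$ and $J$ of order $\le k$ and $u$-order $\le1$. As long as $F_{12}\le1$, the preceding remarks and Lemma 6 give
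$$|Lf|\lesssim F_k+\sum|\mathcal Z^{k;1}\Psi|\qquad(k\le21).$$
Gronwall's inequality in $L^\infty(\mathbb T)$, with continuity in $t$, gives $F_{12}\lesssim\epsilon$. Gronwall's inequality in $L^2(\mathbb T)$ then gives $\|F_{21}\|_{L^2(P_0)}\lesssim\epsilon$. Here the initial values at $t=u=0$ are controlled by the trace theorem and the extra order just noted. Lemma 6 gives (H2).

The $t$- and $y$-derivatives of $\varpi$ are converted in the same way. Its $u$-derivatives reduce to these by repeated use of its equation,
$$\varpi_u=-\mu(\varpi_t+v^2\varpi_y). \tag{13}$$
Thus Theorem 1 applies.

### 6.3 Two supplementary estimates

Two parts of (iii) do not follow directly from Theorem 1(b): the bounds on $P_u^t$, and the extra derivative of $\operatorname{tr}\chi$. Both are now linear estimates. Fix $T<T_*$ with $T\le T_1$, and put $d=J_\star(T)$, so that $J\gtrsim\tau\gtrsim d$.

**Lemma 7.** *A small derivative of $u$-order $\le1$ has $L^2(P_u^T)$ norm $O(\epsilon)$ if its order is $\le18$, and $O(\epsilon d^{-3})$ if its order is $\le21$.*

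*Proof.* Integrating from $P_0$ and using Theorem 1(b) gives $O(\epsilon)$ up to order $18$ and $O(\epsilon/d)$ up to order $20$. Let $\mathcal E$ be the sum of the absolute values of these derivatives of order $\le20$ and of all the quantities $Z$ in (7). By Proposition 4, $\|\mathcal E\|_{L^2(P_u^T)}\lesssim\epsilon/d$.

Let $|\beta|=20$ and $\beta_u\le1$. Put
$$\psi_\beta=\partial^\beta p/J,\qquad W=\partial^\beta U_y+\psi_\beta U_u .$$
Formula (7) for $\partial_u\partial^\beta$, together with (3b), gives
$$J\partial^\beta\zeta+E_pU_u\,\partial^\beta p=O(\mathcal E).$$
Insert this into $\partial^\beta$ of (3a), as in Lemma 2, to get
$$J(L\partial^\beta U+\Lambda_pW)=O(\mathcal E).$$
Formula (7) for $\partial_y\partial^\beta$ and $\partial_t\partial^\beta$, together with (4), shows that $EW$ and $EL\partial^\beta U$ are $O(\mathcal E)$. Since $E\Lambda_pr=EE^Th\neq0$, applying $E$ to the last display also bounds $J\,r\cdot W$. Hence
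$$|W|+|L\partial^\beta U|\lesssim\mathcal E/d .$$

If $\beta_t=0$, then $\psi_\beta$ vanishes initially. By (4),
$$|L\psi_\beta|\lesssim\mathcal E/d^2+\sum_{\gamma}|\psi_\gamma|,$$
where the sum is over $|\gamma|=20$, $\gamma_u\le1$, $\gamma_t=0$. Gronwall's inequality gives $\|\psi_\beta\|_{L^2(P_u^T)}\lesssim\epsilon d^{-3}$. This bounds the derivatives of order $21$ that contain no $\partial_t$. The rest follow by induction on the number of $t$-derivatives, using $\partial_t=L+\lambda_p\partial_y$ and the bounds for $L\partial^\beta U$ and $L\partial^\beta\phi$. ∎

**Lemma 8.** *For $\partial^\beta\in\{\partial_y^{20},\partial_y^{19}\partial_u\}$, we have $\|J\partial^\beta p_y\|_{L^2(\Sigma_T)}\lesssim\epsilon d^{-3/2}$.*

*Proof.* Since $L=D+c\,\partial_{\mathbf n}$, the definition of the curl and the Euler equations give
$$\mathbf n\cdot\partial_{\mathbf e}v=\mathbf e\cdot\partial_{\mathbf n}v-e^\varrho\varpi,\qquad \partial_{\mathbf e}\sigma=\mathbf e\cdot\partial_{\mathbf n}v-c^{-1}\mathbf e\cdot Lv,\qquad c\,\mathbf e\cdot\partial_{\mathbf e}v=-L\sigma-\mathbf n\cdot Lv .$$
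Moreover,
$$Lp=g^2(\mathbf n\cdot\partial_{\mathbf e}v+c'\partial_{\mathbf e}\sigma),\qquad h\cdot\zeta=\frac{c}{\sqrt2g^2}(\mathbf e\cdot\partial_{\mathbf n}v+p\,\mathbf e\cdot\partial_{\mathbf e}v).$$
Therefore, for a smooth vector $z(U,p)$,
$$Lp=q\,h\cdot\zeta+z\cdot LU-g^2e^\varrho\varpi,\qquad q=\frac{\sqrt2g^4(1+c')}{c}. \tag{14}$$
Note that $q|h|^2=\lambda_Ur$.

Write $\equiv$ for equality modulo $Q+Q'p_y$, where $Q,Q'$ are sums of terms of weight $0$. Put $b=r\cdot U_u$, so that $U_u=br-JE^+\zeta$. Equation (5) and the $y$-derivative of (14) give
$$Lb\equiv J(h\cdot\zeta)_y+|h|^2b\,p_y,\qquad Lp_y\equiv q(h\cdot\zeta)_y+z\cdot LU_y+\lambda_{pp}p_y^2 .$$
Also $(\lambda_Ur)b\,p_y\equiv-(LJ)p_y$. Hence $\Xi=Jp_y-qb-Jz\cdot U_y$ satisfies
$$L\Xi\equiv(2LJ+J\lambda_{pp}p_y)\,p_y .$$

Apply $\partial^\beta$, recalling that $LJ=-\lambda_UU_u$ is of first order. Since $\partial^\beta\Xi=J\partial^\beta p_y+O(S)$,
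$$L\partial^\beta\Xi=\frac{2LJ+O(\epsilon)}J\,\partial^\beta\Xi+O\Big(\frac SJ+|\partial_y^{20}\Xi|+|\partial_y^{19}\partial_u\Xi|\Big).$$
Where $J\le1/2$, Theorem 1(c) gives $LJ\le-1/(4T_1)$. So the coefficient of $\partial^\beta\Xi$ is bounded above everywhere. Initially $\partial^\beta p_y=0$. Gronwall's inequality and Proposition 4 give
$$\|\partial^\beta\Xi\|_{L^2(\Sigma_T)}\lesssim\epsilon+\int_0^T\epsilon\,\tau^{-5/2}\,dt\lesssim\epsilon d^{-3/2}.$$
The same bound follows for $J\partial^\beta p_y$. ∎

### 6.4 Proof of Theorem 5

**(i)** By (3b), $\breve XU=br+O(\epsilon)$. Hence
$$\breve X\sigma=\breve Xv^1+O(\epsilon),\qquad \lambda_UU_u=(1+c')\breve Xv^1+O(\epsilon). \tag{15}$$
For $u_0=1$ this gives $\kappa_*=(1+O(a))\delta_*+O(\epsilon)$, where the first constant depends only on the equation of state. Thus $\kappa_*T_1\ge3/2$. Theorem 1(d) and the continuation argument of Section 5 give (i).

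**(ii)** All quantities of $u$-order $\le2$ are covered by Theorem 1(a), Lemma 6 and (13). The Cartesian gradient of $\varpi$ is $O(\epsilon)$ because $\sqrt{cg}\,\partial_1\varpi$ is a component of $\zeta$.

In the expansions of $\breve X^3\Psi$, $\breve X^2\Gamma$ and $\breve X^2\mu$, the only factors of $u$-order $3$ are $U_{uuu}$ and $J_{uu}$. Theorem 1(a) controls these and their $L$-derivatives. In $\breve X^j\Psi$ and $\breve X^j\Gamma$, each product either has a small factor or has only factors $\partial_u^iU$. Its $L$-derivative is therefore $O(\epsilon)$.

Finally, $L\mu-\Gamma$ is $J$ times a sum of terms with factors of $u$-order $0$. Applying $\partial_u^j$ and commuting with $L$ gives the formula for $L\breve X^j\mu$, since the commutators contain a $y$-derivative.

The bounds for $\operatorname{tr}\chi$ also hold for the projected Lie derivatives of $\chi=\operatorname{tr}\chi\,(g/c)^2dy^2$ and of $\chi^\#$, the form used in [LS18]. Indeed, a frame field $\mathcal Z$ sends $f\,dy^2$ to $(\mathcal Zf+2f\,\partial_y(\mathcal Zy))\,dy^2$.

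**(iii)** Combine Theorem 1(b) with Lemmas 6 and 7. The only factors of order $22$ in $Y^{20}\operatorname{tr}\chi$ and $Y^{19}\breve X\operatorname{tr}\chi$ are those estimated in Lemma 8.

**(iv)** Each listed function has a bounded $L$-derivative, by Theorem 1(a) and the remark after Lemma 6. It therefore extends along the rays. Near a zero of $\mu$, Theorem 1(d) gives $\lambda_UU_u\ge\delta_*/2-O(\epsilon)$. The lower bound follows from (15), the identity $\breve X\varrho=\breve X\sigma/c$, and the smallness of $a$. Where $\mu>0$, $X\Psi=\breve X\Psi/\mu$ is finite. ∎

### 6.5 An open set of data

Unless the gas is a Chaplygin gas, $1+c'$ is nonzero at some density. Take that density as the background. Choose $f\in C_c^\infty(0,1)$ with values in the range of $\sigma$ and with $f+c(f)$ non-constant. The data
$$v^1=\sigma=f(x^1),\qquad v^2=0$$
launch a simple wave with $\kappa_*>0$. All its small derivatives vanish.

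Perturb $(\sigma,v)$ by at most $\epsilon$ in $H^{25}(\mathbb R\times\mathbb T)$. At $t=0$, the small quantities in (H1) and (E1) are smooth functions of the Cartesian derivatives of the data, so they are $O(\epsilon)$.

On and ahead of $P_0$, the solution agrees with a solution whose data are $O(\epsilon)$-close to the constant state. That solution exists up to time $T_1$ and stays $O(\epsilon)$-close in $H^{25}$. This gives (H2) and (E2).

So for small $\epsilon$, Theorem 1 applies with $T_1=2/\kappa_*$, whatever the amplitude of $f$. Theorem 5 applies when that amplitude is small.

Finally, $\varpi$ is constant along particle paths. If the perturbation has no zero of the vorticity in $\{0\le x^1\le2+2T_1\}$, then $|\varpi|$ is bounded below throughout the region. The vorticity is then nonzero at the shock, while $\varpi$ remains uniformly Lipschitz.
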